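\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Qp{\mathbf Q_p}\def\Zp{\mathbf Z_p}\def\PP{\mathbf P^1}
\def\O{\mathcal O}\def\V{\mathcal V}\def\F{\mathcal F}\def\R{\mathcal R}
\def\D{\mathcal D}\def\W{\mathcal W}\def\E{\mathcal E}\def\G{\mathcal G}
\def\cL{\mathcal L}\def\LL{\mathbb L}\def\UU{\mathbb U}
\def\ho{\mathbin{\widehat\otimes}}\def\eps{\varepsilon}
\def\dR{\mathrm{dR}}\def\rig{\mathrm{rig}}\def\an{\mathrm{an}}
\def\im{\operatorname{im}}\def\Hom{\operatorname{Hom}}
\def\Res{\operatorname{Res}}\def\Spd{\operatorname{Spd}}
\def\can{\operatorname{can}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

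\begin{document}
\title{The boundary of the Drinfeld coverings and $(\varphi,\Gamma)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any finite extension of $\Qp$. We show that the germs along $\PP(F)$ of differential forms on the coverings of Drinfeld's half-plane form, in each supercuspidal component, the Lubin--Tate $(\varphi,\Gamma)$-module of the Langlands parameter. This extends to ${\rm GL}_2(F)$, for every Hodge filtration, the description of the de Rham complex by $(\varphi,\Gamma)$-modules due to Dospinescu and Le Bras. For $F=\Qp$ it proves their conjecture on the geometric nature of Colmez's sheaf.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Breuil--Strauch conjecture, proved by Dospinescu and Le Bras \cite[Th.~1.2, 1.4]{DLB}, expresses the de Rham complex of the Drinfeld coverings for ${\rm GL}_2(\Qp)$ through the $p$-adic Langlands correspondence. Colmez \cite{Co1} builds the representations in question from a $(\varphi,\Gamma)$-module, which he spreads into an equivariant sheaf on $\PP(\Qp)$. In \cite{DLB} the map between the two sides comes from Emerton's local--global compatibility theorem. It exists only for $\Qp$, and it gives no geometric meaning to the $(\varphi,\Gamma)$-module itself. That paper ends with a conjecture \cite[\S12.3]{DLB}: Colmez's sheaf should consist of the germs of functions at the boundary of the covering. We prove this conjecture, and we do so by a method which works for every finite extension of $\Qp$.

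\subsection{The main results}
Let $F$ be a finite extension of $\Qp$ with uniformizer $\varpi$, let $G={\rm GL}_2(F)$, and let $\Omega=\PP-\PP(F)$, with coordinate $z$. Our coefficient field is $K=\mathbf C_p$. Let $\check G$ be the group of units of the quaternion division algebra over $F$. Fix an irreducible smooth representation $\rho$ of $\check G$ of dimension $>1$. After an unramified twist, $\rho$ is trivial on $\varpi$, and we assume this throughout. The $\rho$-part of the structure sheaf of the Drinfeld tower is a $G$-equivariant vector bundle with connection $\V$ on $\Omega$. Thus $\V(\Omega)$ is the space denoted $\O(\Sigma_n)^\rho$ in \cite{DLB}.

The Jacquet--Langlands and local Langlands correspondences attach to $\rho$ a supercuspidal representation $\pi$ of $G$ and a $(\varphi,{\rm Gal}_F)$-module $M$ of rank $2$. The Weil representation $\sigma$ of $M$ is irreducible, and its underlying space is the component of $K\otimes M_{\dR}$ at the inclusion $F\subset K$. Colmez, Dospinescu and Nizio\l{} \cite{CDN} deduce from the Hyodo--Kato isomorphism that
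\begin{equation}\label{HK}
H^1_{\dR}(\Omega,\V)=\sigma\otimes\pi^*.
\end{equation}
The normalizations are fixed in \S\ref{tower}.

A vector bundle on $\Omega$ has a \emph{boundary sheaf} on $\PP(F)$. Its sections over a compact open set $U$ are the sections of the bundle over $B\cap\Omega$, in the limit over smaller and smaller finite unions of discs $B\supset U$. Let $\F^0$ and $\F^1$ be the boundary sheaves of $\V$ and $\V\otimes\Omega^1$. The monoid $P^+=\mat{\O_F-\{0\}}{\O_F}01$ acts on their sections over $\O_F$, using extension by zero. It also acts on any $(\varphi,\Gamma)$-module over the Lubin--Tate Robba ring $\R$. One such module is the $p$-adic differential equation $N_{\rig}(M)$, with its connection $\partial$ (\S\ref{phigamma}).

\begin{theorem}\label{main1}
The topological $P^+$-module $\F^1(\O_F)$ is a $(\varphi,\Gamma)$-module of rank $2$ over $\R$, and there is an isomorphism, unique up to a scalar,
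\[\F^1(\O_F)\simeq N_{\rig}(M).\]
It turns multiplication by $z$ into $\partial$, and $-d/dz$ into multiplication by $t$. In particular, $d$ identifies $\F^0(\O_F)$ with $tN_{\rig}(M)$.
\end{theorem}

We now bring in the Hodge filtration. Let $k\geq1$, and put
\[\V^0_k=\V\otimes\O_{\PP}(k-1)\otimes{\det}^{k-1},\qquad
\V^1_k=\V\otimes\Omega^1\otimes\O_{\PP}(1-k).\]
Let $\F^0_k,\F^1_k$ be their boundary sheaves, so that $\F^1_k(\O_F)=\F^1(\O_F)$ as a $P^+$-module. The map $d_k:\V^0_k\to\V^1_k$, $f\mapsto f^{(k)}dz$, is $G$-equivariant. For $k=1$ this is the de Rham complex. Put $\pi_k=\pi\otimes H^0(\PP,\O(k-1))$, and let $\pi_k^\vee\subset\pi_k^*$ be its locally algebraic contragredient. The cokernel of $d_k$ on global sections is $\sigma\otimes\pi_k^*$, and its kernel on $H^1_c$ is $\sigma\otimes\pi_k^\vee$ (see \S\ref{global}). For a line $\cL\subset\sigma$, the recipe of Breuil and Strauch gives
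\[\W_\cL=\{\omega\in\V^1_k(\Omega):[\omega]\in\cL\otimes\pi_k^*\},\qquad
\Pi_\cL=H^1_c(\Omega,\V^0_k)/(\cL\otimes\pi_k^\vee).\]
On the Galois side, Berger's construction attaches to $\cL$ and to the weights $0,k$ a $(\varphi,\Gamma)$-module $D_{\rig}(M,\cL,k)$, lying between $t^kN_{\rig}(M)$ and $N_{\rig}(M)$.

\begin{theorem}\label{main2}
Let $\D_\cL\subset\F^1_k$ be the $G$-equivariant subsheaf generated by $d_k\F^0_k$ and $\W_\cL$.

a) The isomorphism of Theorem \ref{main1} identifies $\D_\cL(\O_F)$ with $D_{\rig}(M,\cL,k)$.

b) There is an exact sequence of representations of $G$
\[0\to\W_\cL\to\D_\cL(\PP(F))\to\Pi_\cL\to0.\]

c) Up to isomorphism, $\D_\cL$ is the only $G$-equivariant sheaf on $\PP(F)$ with the following properties. Its central character is that of $\V^1_k$. Its $P^+$-module of sections over $\O_F$ is $D_{\rig}(M,\cL,k)$. The action of $\overline N=\mat10{\varpi\O_F}1$ on this module extends to a separately continuous action of the locally $F$-analytic distributions on $\overline N$, in which $u^-=\mat0010$ acts by $-\partial(t\partial-k)$.
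\end{theorem}

So the sheaf $D_{\rig}\boxtimes-$ exists for ${\rm GL}_2(F)$, it is characterized without reference to geometry, and the two halves of its space of global sections are the Breuil--Strauch representations.

When $F=\Qp$ we can compare with Colmez's construction. We use the setting of \cite{DLB}: the central character is trivial, $k=1$, and all objects are defined over a finite extension $L$ of $\Qp$. For an $L$-line $\cL\subset M_{\dR}$, let $V_\cL$ be the Galois representation with $D_{\rm pst}=M$, weights $0,1$ and filtration $\cL$.

\begin{theorem}\label{main3}
The conjecture of \cite[\S12.3]{DLB} is true. More precisely, there is a $G$-equivariant isomorphism $\D_\cL\simeq D_{\rig}(V_\cL)\boxtimes-$ which identifies
\[\F^0=tN_{\rig}(M)\boxtimes-,\quad \W_\cL=(\Pi(V_\cL)^{\an})^*,\quad
\V(\Omega)=(\Pi(V_\cL)^{\an}/\Pi(V_\cL)^{\rm sm})^*.\]
Hence Colmez's sequence $0\to\Pi(\pi,0)^*\to tN_{\rig}(M)\boxtimes\PP\to\Pi(\pi,2)\to0$ is isomorphic to
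$0\to\V(\Omega)\to\F^0(\PP(\Qp))\to H^1_c(\Omega,\V)\to0$.
\end{theorem}

\begin{remark}
a) The last two identifications in the display are the isomorphisms of \cite[Th.~1.4, 1.2]{DLB}. We do not use these theorems, nor completed cohomology. Global methods enter only through \cite{CDN}, which relies on the classical local--global compatibility of Carayol and Saito.

b) Pan \cite{Pan} reproved the Breuil--Strauch conjecture for Galois representations of global origin, and the presentation of $\Pi_\cL$ as a quotient of $H^1_c$ follows his. For general $F$, Qiu and Su \cite{QS} found representations of this type in the completed cohomology of unitary Shimura curves; see also \cite{Su}. Ardakov and Wadsley \cite{AW} studied $\V(\Omega)$ for the first covering. These works do not extract a $(\varphi,\Gamma)$-module from the tower. To our knowledge Theorem \ref{main1} is new even for $F=\Qp$.

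c) The hypothesis $\dim\rho>1$ is necessary: for trivial $\rho$, the germ $dz$ is killed by $t$. For $F\neq\Qp$ we work over $\mathbf C_p$, since the Fourier transform involves a Lubin--Tate period. We make no claim about unitary completions of $\Pi_\cL$.
\end{remark}

\subsection{Overview of the proof}
By $p$-adic Fourier theory, $\Delta=\F^1(\O_F)$ is a module over the ring of functions on the open unit disc. We first show that sections near the boundary of $\Omega$ have their spectrum near the boundary of the disc, and that sections away from the boundary of $\Omega$ have their spectrum away from it. The first assertion uses the cuspidality of $\pi$. The compactness argument of Cartan--Serre and Kiehl then shows that $\Delta$ is a vector bundle on a boundary annulus. Its rank is a dimension of Whittaker functionals, namely $2$.

The main task is to compute the monodromy of $\Delta$. The quotient of $\Omega$ by translations is a punctured Banach--Colmez space $Z$, defined over $\overline{\mathbf F}_p$. Over a base with two untilts, $Z$ is therefore a quotient of two different half-planes. An explicit kernel converts a smooth character of translations on the first into the universal locally analytic character on the second. It carries Whittaker classes in the $p$-adic pro-\'etale cohomology of the tower to Weil-equivariant sections of $\Delta$. Where the two untilts coincide, these sections can be computed, and they are nonzero.

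This step is inspired by the $\ell$-adic Fourier transform of Ansch\"utz and Le Bras \cite{AL}, which exchanges the Banach--Colmez spaces of $\O(-1)[1]$ and $\O(1)$. The idea that the Lie algebra action determines the action of $G$, used for Theorem \ref{main2}~c), goes back to Colmez \cite{Co2}.

\subsection{Plan of the article}
Section \ref{coverings} contains the facts we need on the tower and a vanishing result. Section \ref{robba} constructs the $\R$-module structure. Section \ref{phigamma} recalls the Galois side. The kernel is constructed in Section \ref{morphism}, which ends with the proof of Theorem \ref{main1}. Theorems \ref{main2} and \ref{main3} are proved in Section \ref{sheaves}.

\section{Notation and conventions}

\begin{enumerate}
\item The residue field of $F$ has $q=p^f$ elements. We use two copies of $\mathbf C_p$: the coefficient field $K$, and a field $C$ on which the Weil group $W_F$ acts. An arithmetic Frobenius has degree $1$. The field $L\subset K$ is a finite extension of $F$ over which $\rho,\pi,M$ are defined, and it may be enlarged. Radii lie in $|K^\times|\cup\{0,\infty\}$.

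\item We put $n(b)=\mat1b01$ and $m(a)=\mat a001$. The group $G$ acts on functions by $(g\phi)(z)=\phi(g^{-1}z)$. The additive group $F$ acts through $n$. If $\psi$ is a smooth character of $F$, a superscript $\psi$ denotes the eigenspace. We put $\im(z)=\inf_{b\in F}|z-b|$.

\item Let $\G$ be a Lubin--Tate group for $\varpi$, with coordinate $T$ and subtraction $\ominus$. For an interval $J\subset[0,1)$, let $\R^J$ be the ring of analytic functions over $K$ on $|T|\in J$. Put $\R^+=\R^{[0,1)}$ and $\R=\varinjlim_\eps\R^{[\eps,1)}$.

Fix a generator $\eta=\exp(t)$ of $\Hom_{\O_K}(\G,\widehat{\mathbf G}_m)$, where $t=\lambda\log_\G T$ and $\lambda\in K^\times$. Put $\partial=d/dt$. By Schneider--Teitelbaum \cite{ST}, sending the Dirac mass at $b$ to $\eta([b]T)$ identifies the algebra of locally $F$-analytic distributions on $\O_F$ with $\R^+$. The Dirac masses span a dense subspace, and the derivative at $0$ corresponds to $t$. The zeros of $t$ are simple. They are the torsion points $\zeta$ of $\G$, and they correspond to the smooth characters $\psi_\zeta(b)=\eta([b]\zeta)$ of $\O_F$.

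\item The monoid $\O_F-\{0\}$ acts $K$-linearly on $\R$ by $T\mapsto[a](T)$. We write $\varphi$ for the action of $\varpi$, and $\Gamma=\O_F^\times$. A $(\varphi,\Gamma)$-module is a finite projective $\R$-module $D$ with a continuous semilinear action of this monoid such that $\varphi^*D\simeq D$. It is a $P^+$-module, with $n(b)$ acting by $\eta([b]T)$. By density, a continuous $K$-linear $P^+$-equivariant map between $(\varphi,\Gamma)$-modules is $\R$-linear.

\item Our Banach spaces over $K$ are of countable type, so they have Schauder bases. Completed tensor product with such a space therefore preserves injections and short exact sequences of Fr\'echet spaces.
\end{enumerate}

\section{Drinfeld coverings and de Rham cohomology}\label{coverings}

\subsection{The tower and its cohomology}\label{tower}
The quotient by $\varpi^{\mathbf Z}$ of a high enough level of the Drinfeld tower is a finite \'etale Galois covering $\Sigma\to\Omega$, and $\rho$ factors through its group. Let $\LL$ be the local system obtained by applying $\Hom_{\check G}(\rho,-)$ to the direct image of the constant sheaf $L$. Then $\V=\LL\otimes_L\O_{\Omega_K}$.

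We use the description of the tower by Scholze and Weinstein (\cite[Th.~6.5.4, 7.2.3]{SW1}, \cite[Lectures 23, 24]{SW2}). Let $S$ be a perfectoid space over $\overline{\mathbf F}_q$. An untilt $S^\sharp$ over $\breve F$ is a divisor on the Fargues--Fontaine curve of $S$ and $F$. For $z\in\Omega(S^\sharp)$, consider the bundle
\[\E_z=\{(x,y)\in\O^2:\ x=zy\text{ on }S^\sharp\}.\]
The limit of the tower is the $\check G$-torsor of isomorphisms $\E_z\simeq\O(-1/2)$. Hence \emph{the fibre of $\LL$ at $z$ is a functor of the bundle $\E_z$ alone}. An element $g\in G$ acts on $\LL$ through $g:\E_z\simeq\E_{gz}$. For $w\in W_F$, let $\underline w$ be the composite of $w$ with the power $-\deg w$ of the absolute $q$-Frobenius. It acts $\overline{\mathbf F}_q$-linearly on $\Spd C$ and on the diamond $\Omega_C$. It changes neither the divisor nor $\E_z$, and the resulting action on $\LL$ is the Weil descent datum.

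Another normalization of the action of $G$ is also in use. It differs from this one by $g\mapsto g/\det g$, and so replaces $\pi$ by its contragredient. We let $\pi$ be the supercuspidal representation for which the next theorem holds with the action just described. For trivial central character there is no difference.

We normalize $M$ as in \cite{DLB}: it is the module of \cite{CDN} with ${\rm JL}=\rho$, with Frobenius divided by $p$. It is free of rank $2$ over $L\otimes\Qp^{\rm nr}$, and has slope $-1/2$ because $\rho(\varpi)=1$. Put
\[M_{\dR}=(\overline{\mathbf Q}_p\otimes_{\Qp^{\rm nr}}M)^{{\rm Gal}_F},\qquad
X^+(M)=(\mathbf B^+_{\rm cris}\otimes_{\Qp^{\rm nr}}M)^{\varphi=1},\]
\[\sigma=K\otimes_{L\otimes\Qp^{\rm nr}}M=K\otimes_{L\otimes F}M_{\dR}.\]
An element $w\in W_F$ acts on $\sigma$ by $w\varphi^{-f\deg w}$. Let $\V_C=\LL\otimes_{\Qp}\O_{\Omega_C}$, and let $\pi_L$ be the model of $\pi$ over $L$.

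\begin{theorem}[{\cite[Th.~0.8]{CDN}}]\label{cdn}
There is a commutative diagram of Fr\'echet $G\times W_F$-modules with exact rows
\[\begin{array}{ccccc}
0\to\V_C(\Omega)&\xrightarrow{\exp}&H^1_{\text{\rm pro\'et}}(\Omega_C,\LL(1))&\to&X^+(M)\ho_L\pi_L^*\to0\\
\|&&\downarrow{\scriptstyle\rm dlog}&&\downarrow{\scriptstyle\theta}\\
0\to\V_C(\Omega)&\xrightarrow{\ d\ }&(\V_C\otimes\Omega^1)(\Omega)&\to&(C\otimes_FM_{\dR})\ho_L\pi_L^*\to0.
\end{array}\]
\end{theorem}

Here $\exp$ is the connecting map of the sequence
\begin{equation}\label{fund}
0\to\Qp(1)\to\UU\xrightarrow{u\mapsto\log u^\sharp}\widehat\O\to0,\qquad
\UU=1+\O^{\flat,\circ\circ}=(\mathbb B^+_{\rm cris})^{\varphi=p}.
\end{equation}
The $v$-sheaf $\UU$ does not depend on the untilt, and the absolute $q$-Frobenius acts on it as multiplication by $q$. Extending scalars in the second row along $L\otimes C\to K$ gives \eqref{HK} and $H^0_{\dR}(\Omega,\V)=0$.

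\subsection{Analyticity of the action}
The following lemma is standard; compare \cite[\S3.3]{DLB}.

\begin{lemma}\label{analytic}
Let $U\subset\Omega$ be an affinoid open, with preimage $\Sigma_U$. For large $h$, the action on $U$ of the rigid analytic group $\mathbf G_h=1+\varpi^h{\rm M}_2$ lifts to an action on $\Sigma_U$ which extends that of $1+\varpi^h{\rm M}_2(\O_F)$.
\end{lemma}

\begin{proof}
The pullbacks of $\Sigma_U$ to $\mathbf G_h\times U$ by the action and by the projection are finite \'etale, and agree along the unit section. For large $h$ this identification extends uniquely to $\mathbf G_h\times U$, and uniqueness makes it an action. On $F$-points it differs from the given action by a map to the finite group ${\rm Aut}(\Sigma_U/U)$. By continuity this map is trivial near $1$.
\end{proof}

So the Lie algebra acts through the connection, and locally $F$-analytic distributions on a compact subgroup act continuously on the sections over any Stein open which it preserves. If we write $t=-d/dz$ and $\partial=z$, then on $\V^1_k$
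\begin{equation}\label{lie}
[\partial,t]=1,\qquad\mat0100=t,\qquad\mat1000=t\partial,\qquad u^-=-\partial(t\partial-k).
\end{equation}

\subsection{The cohomology of horizontal strips}
For $0\leq s<r\leq\infty$, put
\[\Omega_{s,r}=\{s<\im(z)<r\},\qquad H^n(s,r)=H^n_{\dR}(\Omega_{s,r},\V).\]
The space $\Omega_{s,r}$ is Stein, and $F$ permutes its connected components transitively. The Fr\'echet space $H^n(s,r)$ is the algebraic dual of a de Rham cohomology group with compact support (see \cite[\S3.2]{DLB}). By Lemma \ref{analytic} the latter is a smooth representation of $F$. Twisted Jacquet functors are exact, so Mayer--Vietoris sequences remain exact on $\psi$-eigenspaces.

\begin{proposition}\label{strips}
a) We have $H^n(s,r)^F=0$ for all $n,s,r$.

b) There is $h$ such that $H^1(0,\infty)^\psi\to H^1(0,1)^\psi$ is an isomorphism whenever $\psi$ is nontrivial on $\varpi^h\O_F$.
\end{proposition}

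\begin{proof}
a) For $(s,r)=(0,\infty)$ this follows from Theorem \ref{cdn}, since $\pi$ is supercuspidal. Mayer--Vietoris then gives, for $0<s<r<\infty$,
\begin{equation}\label{MV}
H^n(0,r)^F\oplus H^n(s,\infty)^F\simeq H^n(s,r)^F.
\end{equation}
By transitivity on components, the spaces $H^0(s,r)^F$ are finite dimensional and the restriction maps between them are injective. The element $m(\varpi)$ shows that $H^0(0,r)^F$ and $H^0(0,r/|\varpi|)^F$ have the same dimension. So every element of $H^0(0,r)^F$ extends to $\Omega$, and is zero. The same argument applies to $H^0(s,\infty)^F$, and \eqref{MV} settles the case $n=0$.

Fix $r$. For $s<r$ close to $r$, the space $\Omega_{s,r}$ is a disjoint union of translates of the annulus $s<|z|<r$. By semistable reduction, if $s$ is close enough to $r$, the preimage of this annulus in $\Sigma$ is a disjoint union of open annuli. Orient them by increasing $\im(z)$. Residues then give an $F$-equivariant isomorphism $H^1(s,r)\simeq H^0(s,r)$. So $H^1(s,r)^F=0$, and $H^1(0,r)^F=0$ by \eqref{MV}. Fixing $s$ instead gives $H^1(s,\infty)^F=0$. A last use of \eqref{MV} concludes.

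b) The locus $\im(z)\geq|\varpi|$ is covered by the images of the affinoid $\{|z|\leq1,\ \im(z)\geq|\varpi|\}$ under the elements $g=n(b)m(\varpi^{-i})$, $i\geq0$. Since $g^{-1}n(c)g=n(\varpi^ic)$, Lemma \ref{analytic} gives a single $h$ such that
\[n(c)-1=t\sum_{n\geq1}c^nt^{n-1}/n!\qquad(c\in\varpi^h\O_F)\]
on the sections over $\Omega_{|\varpi|,\infty}$ and over $\Omega_{|\varpi|,1}$. So $\varpi^h\O_F$ acts trivially on the cohomology of these two strips. Apply Mayer--Vietoris.
\end{proof}

\section{The $\R$-module structure on $\F^1(\O_F)$}\label{robba}

The goal of this section is the following result.

\begin{theorem}\label{finite}
The $P^+$-module $\Delta=\F^1(\O_F)$ is a $(\varphi,\Gamma)$-module of rank $2$. Multiplication by $z$ is a connection $\partial$ on $\Delta$, and $c\in{\rm Lie}\,\Gamma=F$ acts by $ct\partial$.
\end{theorem}

\subsection{Localization of the spectrum}
For integers $0\leq i<j\leq\infty$, put
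\[X_{i,j}=\{|z|\leq1,\ |\varpi|^j<\im(z)<|\varpi|^i\},\qquad E_{i,j}=(\V\otimes\Omega^1)(X_{i,j}).\]
These are Fr\'echet $\R^+$-modules on which $t$ acts by $-d/dz$, and $\Delta=\varinjlim E_{i,\infty}$.

Let $\zeta$ be a torsion point, and let $\psi$ be a character of $F$ extending $\psi_\zeta$. The functions $T-\zeta$ and $t/(T-\zeta)$ generate the unit ideal. So the kernel and cokernel of $T-\zeta$ are the $\psi_\zeta$-eigenspaces in those of $t$. The strip $\Omega_{|\varpi|^j,1}$ is the disjoint union of the translates of $X_{0,j}$ by $F/\O_F$. Hence, on $E_{0,j}$,
\begin{equation}\label{fibre}
\ker(T-\zeta)=H^0(|\varpi|^j,1)^\psi,\qquad{\rm coker}(T-\zeta)=H^1(|\varpi|^j,1)^\psi.
\end{equation}
In particular, \emph{$T$ is bijective on $E_{0,j}$}, by Proposition \ref{strips}~a).

Let $E$ be one of the $E_{i,j}$, and let $A$ be a Banach or Fr\'echet $\R^+$-algebra. On $E\ho_KA$, write $T$ for $T\otimes1$, and $T',t'$ for $1\otimes T,1\otimes t$. Put
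\[\delta=T\ominus T',\qquad E[A]=(E\ho A)/\delta(E\ho A).\]
Note that $\delta$ is $T-T'$ times a unit of $\O_F[[T,T']]$. We say that $E$ is \emph{null over $A$} if $\delta$ is bijective. The inverse is then continuous, so $E$ is also null over every Banach $A$-algebra.

\begin{lemma}\label{null}
a) For each $\eps<1$ there is $i(\eps)$ such that $E_{i,j}$ is null over $\R^{[0,\eps]}$ whenever $i(\eps)\leq i<j\leq\infty$.

b) For each $j<\infty$ there is $\eps(j)<1$ such that $E_{i,j}$ is null over $\R^J$ for all $i<j$ and all closed intervals $J\subset[\eps(j),1)$.
\end{lemma}

\begin{proof}
a) Choose $\eps_0>0$ so small that $e=\exp(zt')$ converges for $|z|\leq1$, $|T'|\leq\eps_0$. On $E_{0,j}\ho\R^{[0,\eps_0]}$ we have
\[e^{-1}n(b)e=\exp(-bt')n(b)=\eta([b]\delta)\qquad(b\in\O_F).\]
By density of the Dirac masses, $e^{-1}Te=\delta$. So every $E_{0,j}$ is null over $\R^{[0,\eps_0]}$.

For large $i$, the map $[\varpi^i]$ sends the disc of radius $\eps$ into that of radius $\eps_0$. We have
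$E_{i,j}=\bigoplus_{b\in\O_F/\varpi^i}n(b)m(\varpi^i)E_{0,j-i}$,
and $[\varpi^i](T)$ acts as $T$ on each copy of $E_{0,j-i}$. Hence $[\varpi^i](\delta)=[\varpi^i](T)\ominus[\varpi^i](T')$ is bijective on $E_{i,j}\ho\R^{[0,\eps]}$. So is its divisor $\delta$.

b) Apply Lemma \ref{analytic} to an affinoid containing $X_{0,j}$. It gives $h$ such that the action of $\R^+$ on $E_{i,j}$ factors through a continuous action of the Banach algebra dual to the functions analytic on cosets of $\varpi^h\O_F$. Since $\R^+$ maps continuously to this algebra, $T$ has spectral radius $<1$ there. If $\eps(j)$ exceeds this radius, then $-\sum_nT^nT'^{-n-1}$ inverts $T-T'$.
\end{proof}

For $i\leq i'<j'\leq j$ there is a Mayer--Vietoris sequence
\[0\to E_{i,j}\to E_{i,j'}\oplus E_{i',j}\to E_{i',j'}\to0.\]
Let $J\subset[\eps(i+1),\eps']$ be a closed interval, let $A$ be a Banach $\R^J$-algebra, and let $\max(i,i(\eps'))<j<\infty$. The coverings $X_{0,\infty}=X_{0,i+1}\cup X_{i,\infty}$ and $X_{i,\infty}=X_{i,j}\cup X_{j-1,\infty}$ and Lemma \ref{null} give
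\begin{equation}\label{excision}
E_{0,\infty}[A]\simeq E_{i,\infty}[A]\simeq E_{i,j}[A].
\end{equation}
Moreover $\delta$ is injective on $E_{i,\infty}\ho A$, since $E_{i,\infty}$ embeds in $E_{j-1,\infty}$.

\subsection{Proof of Theorem \ref{finite}}
For a closed interval $J\subset[\eps(2),1)$, put $\Delta_J=E_{0,\infty}[\R^J]$.

\begin{lemma}\label{coherent}
The $\R^J$-module $\Delta_J$ is finite projective, and $E_{0,\infty}[A]=A\otimes_{\R^J}\Delta_J$ for every Banach $\R^J$-algebra $A$.
\end{lemma}

\begin{proof}
Take $i=1$ and $j$ as in \eqref{excision}. The restriction $r:E_{0,\infty}\to E_{1,j}$ factors through the restriction from an affinoid of $X_{0,\infty}$ to a relatively compact subaffinoid, which is completely continuous. So $r(x)=\sum_n\alpha_n(x)y_n$, where the linear forms $\alpha_n$ are equicontinuous and $y_n\to0$. Extend $r$ and the $\alpha_n$ linearly over $\R^J$.

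By \eqref{excision} and the open mapping theorem, $y_n=r(x_n)+\delta y'_n$ for null sequences $x_n\in E_{0,\infty}\ho\R^J$ and $y'_n\in E_{1,j}\ho\R^J$. Choose $n_0$ with $|\alpha_l(x_n)|\leq1/2$ for all $l$ and all $n>n_0$, and put $u(x)=\sum_{n>n_0}\alpha_n(x)x_n$. Then $\sum u^n$ converges and inverts $1-u$, and
\[r((1-u)x)\equiv\sum_{n\leq n_0}\alpha_n(x)y_n\pmod\delta.\]
As $r$ is surjective modulo $\delta$, the $y_n$ with $n\leq n_0$ generate $\Delta_J$.

Since $[z,n(b)]=b\,n(b)$, multiplication by $z$ is a connection for the derivation $\partial$ of $\R^+$. This derivation is invariant on $\G$, so $z\otimes1+1\otimes\partial$ commutes with $\delta$ and defines a connection on $\Delta_J$. A coherent module with connection on an annulus is projective. Choosing a section, we get a continuous bijection, hence a topological isomorphism,
\[(E_{0,\infty}\ho\R^J)\oplus\Delta_J\to E_{0,\infty}\ho\R^J,\]
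equal to $\delta$ on the first summand. Extending scalars to $A$ gives the last assertion.
\end{proof}

The $\Delta_J$ thus form a vector bundle on $\eps(2)\leq|T|<1$. Let $\Delta(\zeta)$ be its fibre at a torsion point $\zeta$ of large order. By \eqref{fibre} and Proposition \ref{strips}~b), restriction gives an isomorphism
\begin{equation}\label{whittaker}
\sigma\otimes(\pi^*)^\psi\simeq\Delta(\zeta)\qquad\text{for every $\psi$ extending $\psi_\zeta$}.
\end{equation}
By existence and uniqueness of Whittaker functionals, the bundle has rank $2$. Its sections $\Delta^\eps$ over the quasi-Stein annulus $\eps\leq|T|<1$ therefore form a finite projective $\R^{[\eps,1)}$-module of rank $2$.

Now consider the double system $Q(i,\eps)=E_{i,\infty}[\R^{[\eps,1)}]$. If $\eps$ is close to $1$ in terms of $i$, then $Q(i,\eps)=\Delta^\eps$. Indeed, we can pass to the limit over $J$ in the exact sequences
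\[0\to E_{i,\infty}\ho\R^J\xrightarrow{\delta}E_{i,\infty}\ho\R^J\to\Delta_J\to0,\]
because the transition maps have dense image. If instead $i\geq i(\eps)$, then $Q(i,\eps)=E_{i,\infty}$. Indeed, $E[\R^+]=E$ by division by $T-T'$, and we can apply Lemma \ref{null}~a) to the topologically split sequence
\[0\to\R^+\to\R^{[0,\eps]}\oplus\R^{[\eps,1)}\to\R^{[\eps,\eps]}\to0.\]
Computing the colimit of $Q$ in both orders gives a topological isomorphism of $\R^+$-modules $\Delta\simeq\varinjlim\Delta^\eps$.

The actions of $\varphi,\Gamma$ are semilinear over $\R^+$, and $\partial$ satisfies the Leibniz rule over $\R^+$. By density of $\R^+[1/T]$, the same holds over $\R$. The sheaf property gives $\Delta=\bigoplus_{b\in\O_F/\varpi}n(b)\varphi(\Delta)$. So $\varphi^*\Delta\to\Delta$ is surjective, hence bijective. The assertion on ${\rm Lie}\,\Gamma$ is \eqref{lie}. This proves Theorem \ref{finite}.\qed

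\subsection{Fibres at torsion points and the Kirillov model}
Realize $\pi$ as the space of locally constant functions with compact support on $F^\times$. Evaluation at $a$ is an eigenvector $\ell_a\in\pi^*$ for $F$. Each nontrivial character occurs for exactly one $a$, and $m(u)\ell_a=\ell_{a/u}$. For $\zeta\neq0$, let $A_\zeta$ be the set of $a$ whose character extends $\psi_\zeta$. These sets are compact, open and disjoint. Each $A_\zeta$ is one orbit of the stabilizer $\Gamma_\zeta\subset\Gamma$ of $\zeta$.

\begin{lemma}\label{kirillov}
For almost all $\zeta$ there is an isomorphism $\iota_\zeta:\sigma\simeq\Delta(\zeta)$ such that the restriction map $H^1_{\dR}(\Omega,\V)\to\Delta(\zeta)$ is
\[\mu\otimes\ell\mapsto\ell(\mathbf 1_{A_\zeta})\,\iota_\zeta(\mu).\]
Up to nonzero scalars, the $\iota_\zeta$ are compatible with the isomorphisms $a:\Delta([a]\zeta)\simeq\Delta(\zeta)$, $a\in\O_F-\{0\}$.
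\end{lemma}

\begin{proof}
Fix $\zeta_1$ of large order. The group $\Gamma_{\zeta_1}$ acts smoothly on $\Delta(\zeta_1)$, which is a finite dimensional Hausdorff quotient of $\sigma\otimes\pi^*$. If $\zeta$ has larger order, then $[a]\zeta=\zeta_1$ for some $a$, and $a:\Delta(\zeta_1)\simeq\Delta(\zeta)$ commutes with $\Gamma_\zeta$. Since $\Gamma_\zeta$ shrinks to $1$, it acts trivially on $\Delta(\zeta)$ for almost all $\zeta$.

For such $\zeta$, the isomorphism $\sigma=\sigma\otimes\ell_a\simeq\Delta(\zeta)$ of \eqref{whittaker} does not depend on $a\in A_\zeta$. Call it $\iota_\zeta$. For $a\notin A_\zeta$, the image of $\sigma\otimes\ell_a$ is zero. This proves the formula for $\ell=\ell_a$, and these elements span a dense subspace.

Compatibility with $\Gamma$ is clear. If $c$ is a $\psi_\zeta$-eigenclass for $\O_F$, its restrictions to the $q$ cosets of $\varpi\O_F$ have the same image in $\Delta(\zeta)$. Hence $\varphi\circ\iota_{[\varpi]\zeta}=q^{-1}\iota_\zeta$.
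\end{proof}

\section{$(\varphi,\Gamma)$-modules and Weil representations}\label{phigamma}

This section adapts constructions of Berger \cite{Be1,Be2} to our coefficients. For the Lubin--Tate setting see also \cite{KR}.

Let $Y=\Spd C\times_{\overline{\mathbf F}_q}\Spd K$, viewed as a perfectoid space over $K$. It is the base change to $K$ of the usual covering of the Fargues--Fontaine curve of $C^\flat$. The group $W_F$ acts on it by the maps $\underline w$ on the first factor. The identification $C=K$ gives a diagonal point $y_0\in Y(K)$, and evaluation at $y_0$ is Fontaine's map $\theta$. There is a natural $W_F$-equivariant map
\[\can:X^+(M)\to\O(Y)\otimes_K\sigma,\]
and $\can(v)(y_0)$ is the image of $\theta(v)$ in $\sigma$.

For any untilt $S^\sharp$ one has $H^0(\O(1))=\varprojlim_{[\varpi]}\G(S^\sharp)$ on the curve of $S$. A nonzero element of the rational Tate module vanishes exactly on $S^\sharp$, to order one \cite[Prop.~II.2.2, II.2.3]{FS}. Fix such an element $\xi=(\zeta_0,\zeta_1,\dots)$ over $\mathbf C_p$. It gives two sections $\xi_C,\xi_K$ of $\O(1)$ over $Y$, which agree at $y_0$. We have
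\[\underline w^*\xi_K=\xi_K,\qquad\underline w^*\xi_C=\kappa(w)\xi_C,\qquad\kappa(w)=\chi_{\rm LT}(w)\varpi^{-\deg w}.\]
Read on the untilt over $K$, the section $\xi_C$ has a zeroth component $T\in\O(Y)$, with $T(y_0)=\zeta_0$. For a closed interval $J$ near $1$, the locus $Y_J=\{|T|\in J\}$ is affinoid perfectoid. We obtain the usual embedding
\[\R\subset\widetilde\R=\varinjlim_\eps\O(Y_{[\eps,1)})=\varinjlim_r\widetilde{\mathbf B}^{\dagger,r}_{\rig}\ho_{\breve{\mathbf Q}_p}K,\]
under which $w$ acts on $\R$ through $\kappa(w)$ when $\deg w\leq0$. The pullback of a $(\varphi,\Gamma)$-module $D$ extends by Frobenius to a $W_F$-equivariant vector bundle $\widetilde D$ on all of $Y$. Equivariant maps defined near $|T|=1$ extend uniquely in the same way.

Let $\R^{\rm sep}\subset\widetilde\R$ be the union of the finite \'etale extensions of $\R$ attached to the finite separable extensions of $\overline{\mathbf F}_q((T))$. By the theory of the field of norms, its Galois group is $\ker\kappa$.

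\begin{definition}
We put $N_{\rig}(M)=(\R^{\rm sep}\otimes_K\sigma)^{\ker\kappa}$, with connection $\partial\otimes1$. Its bundle on $Y$ is $\O_Y\otimes\sigma$. For a line $\cL\subset\sigma$, we let $D_{\rig}(M,\cL,k)$ be the sub-$(\varphi,\Gamma)$-module
\[\{x\in N_{\rig}(M):(w\,\partial^nx)(y_0)\in\cL\text{ for }0\leq n<k\text{ and }\deg w\gg0\}.\]
\end{definition}

Replacing $\xi$ by $\kappa(w)\xi$ transports these modules by $w$, so the choice of $\xi$ does not matter. The endomorphisms of $N_{\rig}(M)$ commute with $t\partial$, so they are those of $\sigma$, that is, scalars. For $F=\Qp$, $\G=\widehat{\mathbf G}_m$ and $k=1$, we recover the scalar extensions of $N_{\rig}(V_\cL)$ and $D_{\rig}(V_\cL)$; see \cite{Be2} or \cite[\S6]{DLB}.

Let $\Lambda\subset M_{\dR}$ be a free $L\otimes F$-summand of rank one, and put
\[V_\Lambda=\{v\in X^+(M):\theta(v)\in C\otimes_F\Lambda\}.\]
Since $M$ is irreducible of slope $-1/2$, the filtration defined by $\Lambda$ is weakly admissible. By \cite{CF}, $V_\Lambda$ is a two-dimensional $L$-representation with $\mathbf B_{\rm cris}\otimes V_\Lambda=\mathbf B_{\rm cris}\otimes M$, and $\theta(V_\Lambda)$ spans $C\otimes_F\Lambda$. So the vectors $\can(v)(y_0)$, $v\in V_\Lambda$, span the line $\Lambda_K\subset\sigma$ defined by $\Lambda$.

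\begin{lemma}\label{recognition}
Suppose that there is a nonzero $L$-linear $W_F$-equivariant map $V_\Lambda\to H^0(Y,\widetilde\Delta)$. Then $\Delta\simeq N_{\rig}(M)$, and every such map is a scalar multiple of $\can$.
\end{lemma}

\begin{proof}
A connection with a Frobenius structure is solvable, by Dwork's argument. We use the $p$-adic local monodromy theorem in the form \cite[Th.~1.5.7]{Ke2}, which rests on \cite[Th.~22.1.4]{Ke1} and does not require a discrete valuation. It says that a solvable connection with Frobenius structure becomes unipotent over $\R^{\rm sep}$. So there is an exact sequence
\[0\to\R^{\rm sep}\otimes\sigma_1\to\R^{\rm sep}\otimes_\R\Delta\to\R^{\rm sep}\otimes\sigma_2\to0,\]
where $\sigma_1\neq0$ is the space of horizontal sections and $\sigma_2$ is that of the quotient. As $\partial w=\kappa(w)w\partial$, the $\sigma_i$ are representations of $W_F$. On each finite extension of $\R$, inertia acts locally analytically through a $p$-adic Lie group, whose Lie algebra acts by multiples of $t\partial$. Hence inertia acts on $\sigma_i$ through a finite quotient.

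Let $t_p$ be the cyclotomic period. For an open subgroup $I$ of inertia, one has $(\widetilde{\mathbf B}^\dagger_{\rig}[1/t_p])^I=\breve{\mathbf Q}_p$, by \cite[Prop.~3.4]{Be1} applied to Tate twists. Expanding in a Banach basis of $K$ over $\breve{\mathbf Q}_p$ gives $(\widetilde\R[1/t_p])^I=K$. The map $\can$ induces $\widetilde\R[1/t_p]\otimes_LV_\Lambda\simeq\widetilde\R[1/t_p]\otimes_K\sigma$. Therefore
\[\Hom_{W_F}(V_\Lambda,\widetilde\R\otimes\sigma_i)=\Hom_{W_F}(\sigma,\sigma_i)\circ\can.\]
By hypothesis this space is nonzero for some $i$. Since $\sigma$ is irreducible of dimension $2$, we get $\sigma_1\simeq\sigma$ and $\sigma_2=0$. Both assertions follow.
\end{proof}

\section{Construction of a $W_F$-equivariant morphism}\label{morphism}

Fix $\eps\geq\eps(2)$ close enough to $1$ that $\varphi^*\Delta^\eps\simeq\Delta^{\eps^{1/q}}$ and that Lemma \ref{kirillov} applies to all $\zeta$ with $|\zeta|\geq\eps$. Choose $\xi$ with $|\zeta_0|\geq\eps$. The fibre of $\widetilde\Delta$ at $y_0$ is then $\Delta(\zeta_0)$. This section proves the following statement.

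\begin{theorem}\label{beta}
After enlarging $L$, there are an $L$-linear $W_F$-equivariant map $\beta:X^+(M)\to H^0(Y,\widetilde\Delta)$ and a constant $c_0\in K^\times$ such that
\[\beta(v)(y_0)=c_0\,\iota_{\zeta_0}(\can(v)(y_0))\qquad(v\in X^+(M)).\]
\end{theorem}

Cohomology is taken in the $v$-topology. Over $Y$, the symbol $\widehat\O$ always denotes the structure sheaf of the untilt over $K$.

\subsection{The kernel}\label{kernel}
Let $Z$ be the $v$-sheaf over $\overline{\mathbf F}_q$ classifying the extensions
\[0\to\O(-1)\xrightarrow{i}\E\xrightarrow{y}\O\to0\]
which are nonsplit at every geometric point. Such an $\E$ is locally isomorphic to $\O(-1/2)$, so $\LL$ is defined on $Z$. Let $\bullet$ be $C$ or $K$. Over $Z\times\Spd\bullet$, the maps $x:\E\to\O$ with $xi=\xi_\bullet$ form an $F$-torsor under $x\mapsto x+by$. Indeed $H^0(\O)=F$, and $H^1(\O)$ vanishes pro-\'etale locally \cite[Prop.~II.2.5]{FS}. The pair $(x,y)$ identifies $\E$ with $\E_z$ for a unique $z\in\Omega_\bullet$. This gives the well-known isomorphism
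\[\Omega_\bullet/F=Z\times\Spd\bullet,\]
which is compatible with $\LL$. So $Z_Y=Z\times Y$ carries two $F$-torsors,
\[p_K:\Omega_K\times_KY\to Z_Y,\qquad p_C:\Omega_C\times_CY\to Z_Y.\]

On their fibre product we have two maps $x_K,x_C:\E\to\O$. The map $\xi_Cx_K-\xi_Kx_C:\E\to\O(1)$ kills $\O(-1)$. Hence there is a unique $s\in H^0(\O(1))$ with
\[\xi_Cx_K-\xi_Kx_C=s\,y.\]
For a section $s'$ of $\O(1)$, put $\mathbf e(s')=\eta(s'_0)\in\widehat\O^\times$, where $s'_0$ is the zeroth component of $s'$ on the untilt over $K$. The map $\mathbf e$ is a homomorphism. For $b\in F$, put
\[\psi(b)=\mathbf e(b\xi_K),\qquad\chi(b)=\mathbf e(b\xi_C).\]
Then $\psi:F\to K^\times$ is a smooth character extending $\psi_{\zeta_0}$, while $\chi(b)=\eta([b]T)\in\O(Y)$ for $b\in\O_F$. Translation by $(b_K,b_C)$ changes $s$ into $s+b_K\xi_C-b_C\xi_K$. So it multiplies $\mathbf e(s)$ by $\chi(b_K)\psi(b_C)^{-1}$. Consequently, multiplication by $\mathbf e(s)^{-1}$ descends to an isomorphism of sheaves on $Z_Y$
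\begin{equation}\label{swap}
\big(p_{C*}(\LL\otimes_L\widehat\O)\big)^{n(b)=\psi(b)}\simeq\big(p_{K*}(\LL\otimes_L\widehat\O)\big)^{n(b)=\chi(b)}=:\mathcal A.
\end{equation}

\begin{lemma}\label{swapprop}
The isomorphism \eqref{swap} is the identity above $y_0$. It carries the action of $\underline w^*$ on the left to the action of $m(\kappa(w))\otimes\underline w^*$ on the right.
\end{lemma}

\begin{proof}
Above $y_0$ we have $\xi_C=\xi_K$, and $s=0$ on the section $x_K=x_C$. For the second assertion put $a=\kappa(w)$. The rule
\[(\E,i,y,x_K,x_C)\mapsto(\E,ai,y,a^{-1}x_K,x_C)\]
defines an automorphism of the fibre product above $\underline w:Y\to Y$. It preserves $\E$ and $s$. It induces $\underline w$ on $\Omega_C$ and $m(a)^{-1}$ on $\Omega_K$, with their given actions on $\LL$.
\end{proof}

\subsection{From cohomology classes to sections of $\widetilde\Delta$}\label{sections}
Choose $J=[\eps,\eps']$ containing $|\zeta_0|$, with $\eps^{1/q}<\eps'$. Choose $j>\max(1,i(\eps'))$, and put
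\[A=\O(Y_J),\qquad U=\{|z|\leq1,\ \im(z)\geq|\varpi|^j\}\subset\Omega_K.\]
Then $Z_0=(U\times_KY_J)/\O_F$ is a quasicompact open subset of $Z_Y$. We define a map
\[R:H^1(Z_0,\mathcal A)\to E_{1,j}[A]=H^0(Y_J,\widetilde\Delta),\]
where the equality comes from \eqref{excision} and Lemma \ref{coherent}.

For $b\in\O_F$, put $g_b=\chi(b)^{-1}n(b)=\eta([b]\delta)$. The operator $\delta$ is injective on $\V(U)\ho A$, since $\V(U)$ embeds in $E_{j-1,j}$, which is null over $A$. By Scholze's computation of the cohomology of $\widehat\O$, in the relative form of \cite[Prop.~2.9]{He},
\[H^n(U\times_KY_J,\LL\otimes_L\widehat\O)=(\V\otimes\Omega^n)(U)\ho A\,(-n).\]
A class $\gamma\in H^1(Z_0,\mathcal A)$ gives an equivariant torsor on $U\times Y_J$. The class of the underlying torsor is fixed by all the $g_b$. It is therefore killed by $\delta$, and so is zero. After choosing a trivialization, the equivariant structure becomes a cocycle $b\mapsto f_b\in\V(U)\ho A$ for the action $g_b$.

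Write $g_b-1=\delta h_b$, so that $h_b\equiv\lambda b$ modulo $\delta$. The cocycle relation gives $(g_a-1)f_b=(g_b-1)f_a$. Cancelling $\delta$, we get $af_b\equiv bf_a$ modulo $\delta$. We set
\[R(\gamma)=f_b\,dz/b\pmod\delta\qquad(b\in\O_F-\{0\}).\]
This does not depend on $b$. It does not depend on the trivialization either, because coboundaries vanish modulo $\delta$.

\subsection{Whittaker classes}\label{classes}
For $l\geq j$, put $B=\varpi^{-l}\O_F$ and
\[U'=\{|z|\leq|\varpi|^{-l},\ \im(z)\geq|\varpi|^l\}\subset\Omega_C.\]
As $l$ grows, the open sets $(U'/B)\times_CY$ exhaust $Z_Y$. Fix $l$ so large that this set contains $Z_0$ and that $H^0(U',\LL)=0$. Enlarge $L$ so that it contains $\psi(B)$; this does not change $\V$, $\Delta$ or $\sigma$. Let $\LL_\psi$ be the local system on $U'/B$ of sections of $\LL$ on which $B$ acts by $\psi$.

Choose $\ell\in\pi_L^*$ on which $B$ acts by $\psi$, and such that $\ell(\mathbf 1_{A_{\zeta_0}})\neq0$ after extension of scalars. This is possible because such eigenvectors span a dense subspace of the corresponding eigenspace of $\pi^*$, and that eigenspace contains some $\ell_a$ with $a\in A_{\zeta_0}$.

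Let $v\in X^+(M)$. Lift $v\otimes\ell$ to $c\in H^1_{\text{pro\'et}}(\Omega_C,\LL(1))$, and put $\omega={\rm dlog}\,c$. By Theorem \ref{cdn}, for each $b\in B$ there is a unique $u_b\in\V_C(\Omega)$ with
\begin{equation}\label{ub}
\psi(b)^{-1}n(b)c-c=\exp(u_b),\qquad\psi(b)^{-1}n(b)\omega-\omega=du_b.
\end{equation}
Since $d$ is a closed embedding, $u_b$ is continuous in $b$.

\begin{lemma}\label{descent}
The image of $c$ in $H^1(U',\LL\otimes_{\Qp}\UU)$ comes from a unique class $\widetilde c(v)\in H^1(U'/B,\LL_\psi\otimes_{\Qp}\UU)$. This class depends only on $v$, is $L$-linear in $v$, and satisfies
\[\underline w^*\widetilde c(v)=q^{-\deg w}\,\widetilde c(wv).\]
Its image under the logarithm of \eqref{fund}, taken over $C$, is the class of the cocycle $\pm u_b$, with a sign independent of $v$.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the preimage of $U'$ in $\Sigma$. A function in $1+\O(\Sigma')^{\circ\circ}$ with $p^n$-th roots for all $n$ is locally constant, because its logarithmic derivative lies in $p^n$ times a fixed bounded set. Hence $H^0(U',\LL\otimes\UU)=0$. A section of $\UU$ is determined by its values at points, so $H^0(B^n\times U',\LL\otimes\UU)=0$ for all $n$. It follows that an $\LL\otimes\UU$-torsor on $U'$ has at most one descent datum for the $\psi$-twisted action. It has one as soon as its two pullbacks to $B\times U'$ are isomorphic.

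Classes in $H^1(B\times U',\LL(1))$ are detected on the slices $\{b\}\times U'$. Indeed,
\[H^1(B\times\Sigma',\Zp(1))=\varprojlim_n{\rm LC}\big(B,H^1_{\text{\'et}}(\Sigma',\mu_{p^n})\big),\]
and $H^1(\Sigma',\Zp(1))$ is torsion free. So by \eqref{ub}, the two pullbacks of $c$ differ by the image under the connecting map of the continuous family $(u_b)$. This difference dies in $H^1(B\times U',\LL\otimes\UU)$, which gives $\widetilde c(v)$. Changing the lift changes $c$ by an exponential, so it does not change $\widetilde c(v)$.

The absolute Frobenius acts trivially on cohomology with coefficients in $\LL$, and acts on $\UU$ by $q$. The formula for $\underline w^*$ thus follows from the equivariance in Theorem \ref{cdn} and from uniqueness.

Finally, the pushout of our torsor under the logarithm has a canonical section, whose preimage is the $\LL(1)$-torsor $c$. Suppose that the action of $b$ moves this section by $u'_b$. Comparing preimages gives $\psi(b)^{-1}n(b)c-c=\pm\exp(u'_b)$. On $U'$ the map $\exp$ is injective, as $H^0(U',\LL\otimes\UU)=0$. So $u'_b=\pm u_b$.
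\end{proof}

\subsection{Proof of Theorem \ref{beta}}
Pull $\widetilde c(v)$ back to $Z_0$. Apply the logarithm $\UU\to\widehat\O$ of the \emph{other} untilt, the one over $K$, and then \eqref{swap}. We get $\gamma(v)\in H^1(Z_0,\mathcal A)$, with cocycle $f_b(v)$. Define
\[\beta(v)=R(\gamma(v))\in H^0(Y_J,\widetilde\Delta).\]

\emph{Equivariance.} Let $\deg w\in\{0,-1\}$ and $a=\kappa(w)$. Work over $Y_J\cap\underline w^{-1}Y_J$, and put $U_1=U\cap aU$. By Lemma \ref{swapprop}, the pullback of $\gamma(v)$ by $\underline w$ is given on $aU$ by the cocycle $ab\mapsto(m(a)\otimes\underline w^*)f_b(v)$ of $a\O_F$. By Lemma \ref{descent}, its restriction to $U_1$ is cohomologous to $q^{-\deg w}f_{ab}(wv)$.

Let $\Res$ denote restriction to $U_1\cap X_{1,j}$ followed by extension by zero to $X_{1,j}$. It commutes with $g_a$, and $g_a-1$ is divisible by $\delta$. Since $m(a)dz=dz/a$, we obtain
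\begin{equation}\label{frob}
w\beta(v)\equiv q^{-\deg w}\Res(f_a(wv))\,dz/a\pmod\delta.
\end{equation}
On the other hand, for any cocycle $f$ we have $g_{-b}f_a=f_a+(g_a-1)f_{-b}$. Hence, on $X_{1,j}$,
\[f_a=\sum_{b\in\O_F/a}g_b\Res(g_{-b}f_a)\equiv q^{-\deg w}\Res(f_a)\pmod\delta.\]
So \eqref{frob} says that $w\beta(v)=\beta(wv)$.

Now fix $w$ of degree $-1$. The sections $w^n\beta(w^{-n}v)$ on $\underline w^{-n}Y_J$, $n\in\mathbf Z$, agree on consecutive overlaps. They therefore glue to a section on $Y$. The resulting map commutes with $w$ and with inertia, hence with $W_F$.

\emph{The value at $y_0$.} The map $R$ commutes with the specialization $A\to K$ at $y_0$. At this point the two logarithms agree, \eqref{swap} is the identity, and $\delta=T\ominus\zeta_0$. By Lemma \ref{descent}, the cocycle specializes to $\pm u_b$ up to a coboundary, where we extend scalars along $L\otimes C\to K$. By \eqref{ub},
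\[-t\,u_1\,dz=(g_1-1)\omega.\]
Both $t=\lambda\log_\G\delta$ and $g_1-1$ are of the form $\lambda\delta(1+O(\delta))$, and $\delta$ is injective on $\V(U)$. Hence $u_1dz\equiv-\omega$ modulo $\delta$. By Theorem \ref{cdn}, the class of $\omega$ is $\can(v)(y_0)\otimes\ell$. Lemma \ref{kirillov} now gives the required formula, with $c_0=\pm\ell(\mathbf 1_{A_{\zeta_0}})$.\qed

\subsection{Proof of Theorem \ref{main1}}
The formula at $y_0$ shows that $\beta$ is nonzero on every $V_\Lambda$. By Lemma \ref{recognition}, $\Delta\simeq N_{\rig}(M)$. The isomorphism is unique up to a scalar. It commutes with ${\rm Lie}\,\Gamma$, hence with $\partial$. Together with Theorem \ref{finite}, this proves Theorem \ref{main1}.\qed

\medskip
The proof also matches the Hodge filtrations. Let $\iota':\sigma\simeq\Delta(\zeta_0)$ be the fibre at $y_0$ of the isomorphism just found. On each $V_\Lambda$, the map $\beta$ is a nonzero multiple of $\can$. Evaluating at $y_0$ gives $\iota'(\Lambda_K)=\iota_{\zeta_0}(\Lambda_K)$. This holds for more than two lines, so $\iota'$ and $\iota_{\zeta_0}$ are proportional. By the last assertion of Lemma \ref{kirillov}, for every line $\cL\subset\sigma$,
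\begin{equation}\label{Drig}
D_{\rig}(M,\cL,k)=\{x\in\Delta:(\partial^nx)(\zeta)\in\iota_\zeta(\cL)\text{ for $n<k$ and almost all }\zeta\}.
\end{equation}

\section{Equivariant sheaves on $\PP(F)$ and end of the proofs}\label{sheaves}

We fix $k$ and $\cL$, and write $D=D_{\rig}(M,\cL,k)\subset\Delta$.

\subsection{The sections of $\D_\cL$}\label{global}
View $H^0(\PP,\O(k-1))$ as the space of polynomials $P(z)$ of degree $<k$. Integration by parts shows that $[z^nt^i\omega]$ is zero for $i>n$, and is $n![\omega]$ for $i=n$. Since $t$ is injective, the map $\omega\mapsto(P\mapsto[P\omega])$ identifies
\[\V^1_k(\Omega)/d_k\V^0_k(\Omega)=\sigma\otimes\pi_k^*.\]
If $\omega$ has class $\mu\otimes\ell$, then Lemma \ref{kirillov} gives
\begin{equation}\label{jets}
(\partial^n\omega)(\zeta)=\ell(\mathbf 1_{A_\zeta}\otimes z^n)\,\iota_\zeta(\mu)\qquad(n<k,\ |\zeta|\geq\eps).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}~a)]
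By \eqref{Drig} and \eqref{jets}, $D$ contains the image of $\W_\cL$. It also contains $t^k\Delta=d_k\F^0_k(\O_F)$. It is stable under restriction to compact open subsets, since $D=\bigoplus_bn(b)\varphi^i(D)$ for all $i$. So $\D_\cL(\O_F)\subset D$.

Conversely, let $x\in D$. The vectors $\mathbf 1_{A_\zeta}\otimes z^n$ are linearly independent, so their images under $\ell\in\pi_k^*$ can be prescribed freely. By \eqref{jets}, there is $\omega\in\W_\cL$ such that $x-\omega$ vanishes to order $k$ at almost all $\zeta$. Then $x-\omega\in t^k\Delta$.
\end{proof}

We note two consequences. First, $\D_\cL\cap\D_{\cL'}=d_k\F^0_k$ for $\cL'\neq\cL$: this holds over $\O_F$, hence everywhere by equivariance. Second, $\W_\cL\to D$ is continuous for the $\R$-module topology of $D$, because \eqref{jets} holds on a fixed annulus.

\begin{proof}[Proof of Theorem \ref{main2}~b)]
Since $\Omega$ is Stein, there are exact sequences
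\[0\to\V^i_k(\Omega)\to\F^i_k(\PP(F))\to H^1_c(\Omega,\V^i_k)\to0\qquad(i=0,1).\]
The map $d_k$ is injective on $\F^0_k$, because $\Delta$ has no $t$-torsion. By Serre duality, $d_k$ on $H^1_c$ is the transpose of the map $d_k$ on global sections for $\rho^\vee$, up to a sign and a twist. That map is injective with closed image, and we have just computed its cokernel. So $d_k$ is surjective on $H^1_c$, and its kernel $\mathcal K$ is a sum of two copies of $\pi'\otimes H^0(\O(k-1))^*$, with $\pi'$ smooth and irreducible. The snake lemma gives
\[0\to\mathcal K\to\sigma\otimes\pi_k^*\to\F^1_k(\PP(F))/d_k\F^0_k(\PP(F))\to0.\]
The Lie algebra kills $\pi'$ and $\pi^*$, and acts irreducibly on $H^0(\O(k-1))$. So the first map comes from an embedding $\pi'^{\oplus2}\to\sigma\otimes\pi^*$, whose image consists of smooth vectors. Comparing lengths gives $\mathcal K=\sigma\otimes\pi_k^\vee$. The last term of the sequence is thus $\sigma\otimes(\pi_k^*/\pi_k^\vee)$.

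The image of $\D_\cL(\PP(F))$ in this space contains $\cL\otimes(\pi_k^*/\pi_k^\vee)$, and meets $\cL'\otimes(\pi_k^*/\pi_k^\vee)$ trivially for $\cL'\neq\cL$. So it equals $\cL\otimes(\pi_k^*/\pi_k^\vee)$. In other words,
\begin{equation}\label{sum}
\D_\cL(\PP(F))=\W_\cL+d_k\F^0_k(\PP(F)).
\end{equation}
The quotient by $\W_\cL$ is $\F^0_k(\PP(F))/d_k^{-1}(\W_\cL)$. By the definition of the connecting map, this is $H^1_c(\Omega,\V^0_k)/(\cL\otimes\pi_k^\vee)$.
\end{proof}

\subsection{Uniqueness of the action of $G$}
\begin{proof}[Proof of Theorem \ref{main2}~c)]
By the proof of a) and the open mapping theorem, $D$ is a topological quotient of $\F^0_k(\O_F)\oplus\W_\cL$. With \eqref{lie}, this shows that $\D_\cL$ has the stated properties.

Let $\D'$ be another such sheaf. Its sections over $b+\varpi^i\O_F$ are $n(b)\varphi^i(D)$. So the identity of $D$ extends to an isomorphism $\Phi:\D'|_F\simeq\D_\cL|_F$ which commutes with the upper triangular group. For a distribution $\nu$ on $\overline N$ and $x\in D$, let $\mathrm B(\nu,x)\in D$ be the difference of the two actions of $\nu$ on $x$. It vanishes when $\nu$ is a power of $u^-$. Write $\bar n(y)=\mat10y1$.

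Fix $x$. By Grothendieck's factorization theorem, $\mathrm B(-,x)$ maps continuously into the Fr\'echet space of sections of $D$ over some annulus $r\leq|T|<1$. This space embeds continuously in the Banach space of sections over a closed subannulus. The function $y\mapsto\mathrm B(\bar n(y),x)$ is locally $F$-analytic with values in that Banach space, and its Taylor series at $0$ is zero. So it vanishes on some $\varpi^h\O_F$.

The closed subspaces $\{x:\mathrm B(\bar n(y),x)=0\text{ for all }y\in\varpi^h\O_F\}$ therefore cover $D$. By Baire's theorem, one of them contains all the sections over a fixed annulus $r\leq|T|<1$. These are dense in $D$, so a single $h$ works for every $x$.

Thus $\Phi$ commutes with $\bar n(\varpi^h\O_F)$ on the stalk at $0$. Conjugating by the diagonal torus, we see that it commutes on this stalk with the whole lower triangular group. If $b$ and $gb$ lie in $F$, then $n(-gb)\,g\,n(b)$ is lower triangular. So $\Phi$ commutes with $g$ on the stalk at $b$. The translates of $\Phi$ under $G$ therefore glue to an equivariant isomorphism on $\PP(F)$.
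\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Now $F=\Qp$, $\G=\widehat{\mathbf G}_m$, $k=1$, and the central character is trivial. The covering $\Sigma$ has its model over $\Qp$, so $\V$ has a model over $L$. Each Fr\'echet space used above is obtained from its model by $\ho_LK$.

Let $\Phi:N_{\rig}(M)\simeq\Delta$ be given by Theorem \ref{main1}. For a suitable continuous $L$-linear form $\alpha:K\to L$, the map $(1\otimes\alpha)\Phi$ is nonzero on the model of $N_{\rig}(M)$. It is continuous and $P^+$-equivariant, so its scalar extension is a nonzero multiple of $\Phi$. We may therefore assume that $\Phi$ is defined over $L$. Applying a continuous projection $K\to L$ shows that the results of \S\ref{global} hold over $L$. The proof of Theorem \ref{main2}~c) is unchanged over $L$. From now on we work over $L$.

Put $V=V_\cL$ and $\Pi=\Pi(V)$. Then $D=D_{\rig}(V)$, and $\det V$ is the cyclotomic character. We use two results, both recalled in \cite[\S\S7.1, 7.2]{DLB}.
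\begin{itemize}
\item By Colmez \cite[Ch.~V]{Co1}, the sheaf $D\boxtimes-$ has trivial central character, $D\boxtimes\PP$ is a topological module over the distribution algebra of $G$, and there is an exact sequence of topological modules
\[0\to(\Pi^{\an})^*\to D\boxtimes\PP\to\Pi^{\an}\to0.\]
\item By Dospinescu \cite{Do}, $u^-$ acts on $D$ by $-t\partial^2=-\partial(t\partial-1)$.
\end{itemize}
Theorem \ref{main2}~c) now gives $D\boxtimes-\simeq\D_\cL$. The equivariant subsheaves $tN_{\rig}(M)\boxtimes-$ and $d\F^0$ have the same sections over $\Zp$, so they coincide. It remains to compare the subspaces of global sections.

\begin{lemma}\label{pairing}
Every $G$-invariant separately continuous pairing between $\V(\Omega)$ and a Fr\'echet representation $E$ of $G$ is zero. The same holds for $\V^\vee(\Omega)$.
\end{lemma}

\begin{proof}
The pairing is jointly continuous. So there is an affinoid $U\subset\Omega$ such that all the forms $\langle-,e\rangle$, $e\in E$, are continuous for the norm of $\V(U)$. By invariance they are also continuous for the norm of $\V(U+b)$, for every $b\in\Qp$. If $|b|$ is large, $(z/b)^{p^n}$ tends to $0$ on $U$ and to $1$ on $U+b$. So $\langle(z/b)^{p^n}\phi,e\rangle$ tends both to $0$ and to $\langle\phi,e\rangle$.
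\end{proof}

By the lemma, the continuous map $\W_\cL\to D\boxtimes\PP\to\Pi^{\an}$ kills $d\V(\Omega)$. It thus factors through $\pi^*$, which is a product of lines. A continuous map from $\pi^*$ to the Banach space $\Pi$ has finite rank. Since $\pi$ is irreducible of infinite dimension, our map is zero. Hence $\W_\cL\subset(\Pi^{\an})^*$.

By the lemma again, the map $(\Pi^{\an})^*\to H^1_c(\Omega,\V\otimes\Omega^1)=\V^\vee(\Omega)^*$ is zero. So $(\Pi^{\an})^*\subset(\V\otimes\Omega^1)(\Omega)$, and the inclusion is continuous by the closed graph theorem. In particular $(\Pi^{\an})^*/\W_\cL$ is a Fr\'echet space. By \eqref{sum} and the description of $\mathcal K$, it embeds $G$-equivariantly in $(M_{\dR}/\cL)\otimes\pi^\vee$. A Fr\'echet space of countable dimension is finite dimensional, and $\pi^\vee$ has no nonzero finite dimensional subrepresentation. Hence $(\Pi^{\an})^*=\W_\cL$.

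Finally, let $\mathfrak g={\rm Lie}\,G$. The space $(\Pi^{\an}/\Pi^{\rm sm})^*$ is the closure of $\mathfrak g\W_\cL$. Since $\mathfrak g$ kills $\pi^*$, this closure lies in the closed subspace $d\V(\Omega)$. Conversely $d\phi=\mat1000d\phi-\mat0100d(z\phi)$ by \eqref{lie}, so $d\V(\Omega)\subset\mathfrak g\W_\cL$. Thus $\V(\Omega)$ is identified with $(\Pi^{\an}/\Pi^{\rm sm})^*=\Pi(\pi,0)^*$. The two exact sequences of the theorem have the same middle term and the same subobject, so they are isomorphic.\qed

\begin{thebibliography}{SW2}
\bibitem[AL]{AL} J.~Ansch\"utz, A.-C.~Le Bras, \emph{A Fourier transform for Banach--Colmez spaces}, arXiv:2111.11116.
\bibitem[AW]{AW} K.~Ardakov, S.~Wadsley, \emph{Global sections of equivariant line bundles on the $p$-adic upper half plane}, arXiv:2312.12395.
\bibitem[Be1]{Be1} L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
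\bibitem[Be2]{Be2} L.~Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).
\bibitem[Co1]{Co1} P.~Colmez, \emph{Repr\'esentations de ${\rm GL}_2(\Qp)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
\bibitem[Co2]{Co2} P.~Colmez, \emph{Correspondance de Langlands locale $p$-adique et changement de poids}, J. Eur. Math. Soc. 21 (2019).
\bibitem[CDN]{CDN} P.~Colmez, G.~Dospinescu, W.~Nizio\l, \emph{Cohomologie $p$-adique de la tour de Drinfeld: le cas de la dimension $1$}, J. Amer. Math. Soc. 33 (2020).
\bibitem[CF]{CF} P.~Colmez, J.-M.~Fontaine, \emph{Construction des repr\'esentations $p$-adiques semi-stables}, Invent. Math. 140 (2000).
\bibitem[Do]{Do} G.~Dospinescu, \emph{Actions infinit\'esimales dans la correspondance de Langlands locale $p$-adique}, Math. Ann. 354 (2012).
\bibitem[DLB]{DLB} G.~Dospinescu, A.-C.~Le Bras, \emph{Rev\^etements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique}, Ann. of Math. 186 (2017); arXiv:1509.00606.
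\bibitem[FS]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[He]{He} B.~Heuer, \emph{Moduli spaces in $p$-adic non-abelian Hodge theory}, arXiv:2207.13819.
\bibitem[Ke1]{Ke1} K.~Kedlaya, \emph{$p$-adic differential equations}, second edition, Cambridge Univ. Press, 2022.
\bibitem[Ke2]{Ke2} K.~Kedlaya, \emph{Monodromy representations of $p$-adic differential equations in families}, arXiv:2209.00593.
\bibitem[KR]{KR} M.~Kisin, W.~Ren, \emph{Galois representations and Lubin--Tate groups}, Doc. Math. 14 (2009).
\bibitem[Pa]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves II}, arXiv:2209.06366.
\bibitem[QS]{QS} T.~Qiu, B.~Su, \emph{Locally analytic vectors in the completed cohomology of unitary Shimura curves}, arXiv:2505.10290.
\bibitem[ST]{ST} P.~Schneider, J.~Teitelbaum, \emph{$p$-adic Fourier theory}, Doc. Math. 6 (2001).
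\bibitem[SW1]{SW1} P.~Scholze, J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\bibitem[SW2]{SW2} P.~Scholze, J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.
\bibitem[Su]{Su} B.~Su, \emph{On the locally analytic ${\rm Ext}^1$-conjecture in the ${\rm GL}_2(L)$ case}, arXiv:2504.17683.
\end{thebibliography}
\end{document}
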